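# The defect group of a singular symplectic variety: weight–monodromy and "perverse = Hodge" for intersection cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weight–monodromy conjecture and the semisimplicity conjecture for the intersection cohomology of every projective symplectic variety, with arbitrary symplectic singularities. For primitive symplectic varieties we also prove the Mumford–Tate conjecture. The method is the defect group of Floccari–Fu–Zhang. To apply it, we prove the Looijenga–Lunts–Verbitsky theorem for all primitive symplectic varieties, which also answers the "perverse = Hodge" question of Felisetti–Shen–Yin. The main new ingredient is a local theorem, which implies that the local intersection cohomology of any symplectic singularity is even and of Hodge–Tate type.

## 1. Introduction

A *symplectic variety* over a field of characteristic zero is a normal, geometrically integral variety $X$ whose smooth locus carries a closed nondegenerate 2-form $\sigma$ that extends to a resolution. Its singularities are rational [Be]. We write $\dim X=d=2n$. It is *primitive* if it is projective, $H^1(X,\mathcal O_X)=0$, and $H^0(X_{\rm reg},\Omega^2)$ is one-dimensional.

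Many examples have non-isolated singularities and no symplectic resolution. This is the case for most moduli spaces of sheaves on a K3 surface with non-primitive Mukai vector [KLS, PR].

We write $IH^i$ for intersection cohomology and $Ih^{r,s}$ for its Hodge numbers. Over a $p$-adic field, the *weight–monodromy conjecture* says that the Weil–Deligne representation of $IH^i(X_{\bar K},\mathbb Q_\ell)$ is *pure of weight $i$*. That is, Frobenius has weight $i+j$ on the $j$-th graded piece of the monodromy filtration.

**Theorem A.** *Let $X$ be a projective symplectic variety over a field $K$. Let $i\ge0$ and let $\ell$ be any prime.*

1. *If $K$ is a finite extension of $\mathbb Q_p$, then $IH^i(X_{\bar K},\mathbb Q_\ell)$ satisfies the weight–monodromy conjecture. The case $\ell=p$ is included.*
2. *If $K\subset\mathbb C$ is finitely generated over $\mathbb Q$, then $IH^i(X_{\bar K},\mathbb Q_\ell)$ is a semisimple Galois representation.*
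3. *If, in (2), $X$ is primitive, then the Mumford–Tate conjecture holds: the identity component of the Zariski closure of the Galois image is $\mathrm{MT}(IH^i(X_{\mathbb C},\mathbb Q))\otimes\mathbb Q_\ell$.*

The *LLV algebra* of a complex projective variety is the Lie subalgebra of $\mathfrak{gl}(IH^*(X,\mathbb Q))$ generated by the $\mathfrak{sl}_2$-triples of all classes in $H^2(X,\mathbb Q)$ that satisfy hard Lefschetz [FSY].

**Theorem B.** *Let $X$ be a complex primitive symplectic variety, and let $H=H^2(X,\mathbb Q)$ with its Beauville–Bogomolov–Fujiki form.*

1. *The LLV algebra of $X$ is $\mathfrak{so}(H\oplus U)$, where $U$ is a hyperbolic plane. The operator acting on $IH^{r,s}$ by $(r-s)/2$ belongs to the subalgebra $\mathfrak{so}(H)_{\mathbb C}$.*
2. *For every Lagrangian fibration of $X$, the perverse filtration satisfies $\dim \mathrm{Gr}^P_iIH^{i+j}(X)=Ih^{i,j}(X)$.*

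Let $I\Omega^r_X$ be the graded de Rham complexes of the intersection complex $IC_X$, recalled in §2.

**Theorem C.** *Let $X$ be a complex symplectic variety, not necessarily proper.*

1. *The form $\sigma^k$ induces an isomorphism $I\Omega_X^{n-k}\to I\Omega_X^{n+k}$ for every $k\geq 0$.*
2. *$\mathcal H^j(I\Omega^r_X)=0$ for $j>r$.*
3. *For every $x\in X$, the stalk $\mathcal H^j(IC_X[-d])_x$ is zero for $j$ odd, and is pure of type $(j/2,j/2)$ for $j$ even.*

### Previous results

*Theorem A.* André [An] proved the Mumford–Tate conjecture in degree two for smooth hyper-Kähler varieties with $b_2\geq4$. Floccari–Fu–Zhang [FFZ] proved it in all degrees for the four known deformation types, completing work of Floccari and Soldatenkov. Tang–Zou [TZ] proved it up to semisimplification for all smooth hyper-Kähler varieties. The strongest previous result is that of Ito–Zou [IZ], who proved all three statements for smooth hyper-Kähler varieties. Theorem A removes smoothness.

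*Theorem B.* In the smooth case, (1) is due to Looijenga–Lunts and Verbitsky [LL, Ve], and (2) to Shen–Yin [SY]. Felisetti–Shen–Yin proved both for irreducible symplectic varieties admitting a symplectic resolution. They asked whether (2) holds in general [FSY, Question 0.3], and stated that they expect both results to hold. Tighe [Ti] proved the LLV theorem for orbifolds, and for isolated singularities when $b_2\ge5$ (in a formulation using $IH^2$). Theorem B makes no assumption on the singularities or on $b_2$.

*Theorem C.* Kaledin proved the analogue of (3) for fibres of symplectic resolutions [Ka, Theorem 2.12]. Xin [Xi] proved sheaf-level symplectic hard Lefschetz theorems when symplectic resolutions exist étale locally.

### Method

The key idea of [FFZ, §6] is that a symmetry of cohomology which is trivial on $H^2$ commutes with the LLV algebra. A Galois group therefore splits into a part governed by $H^2$ and a commuting *defect*. We apply this to $IH^*(X)$ as a module over $H^2(X)$, and prove that the Galois action through the defect group is finite (§5).

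Two inputs were missing in the singular case. One is the LLV algebra itself (§3). The other is a comparison between $\ell$-adic and crystalline Frobenius on intersection cohomology (§4). We deduce both from Theorem C.

## 2. The local theorem

### 2.1. Hodge modules

We use the following results of Saito [Sa1, Sa2]; see also [KS]. Let $X$ be an irreducible complex variety of dimension $d$. Put $\mathcal K_X=\mathrm{DR}(IC_X)[-d]$, computed in a local embedding into a manifold. Write its exhaustive Hodge filtration decreasingly, and put
$$I\Omega^r_X=\mathrm{gr}_F^r\mathcal K_X[r]\in D^b_{\rm coh}(X).$$

* **(H1)** On $X_{\rm reg}$ we have $I\Omega^r=\Omega^r$. The complex $\mathcal K_X$ lies in degrees $\le d$, so $\mathcal H^j(I\Omega^r)=0$ for $r+j>d$.
* **(H2)** $R\mathcal Hom(I\Omega^r,\omega_X^\bullet)\cong I\Omega^{d-r}[d]$.
* **(H3)** Let $f:Y\to X$ be a projective resolution that is an isomorphism over $X_{\rm reg}$. Then $IC_X$ is a direct summand of $f_*\mathbb Q_Y[d]$ in the derived category of mixed Hodge modules. This gives maps $I\Omega^r\xrightarrow{\iota}Rf_*\Omega^r_Y\xrightarrow{\pi}I\Omega^r$ with $\pi\iota=1$. In particular, $I\Omega^r=0$ unless $0\le r\le d$.
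* **(H4)** The analytification of $I\Omega^r_X$ is compatible with local analytic isomorphisms, and $I\Omega^r_{\mathbb C^2\times S}\cong\bigoplus_a\Omega^a_{\mathbb C^2}\boxtimes I\Omega_S^{r-a}$.
* **(H5)** The analytic complex $\mathcal K_X^{\rm an}$ computes $IC_X[-d]\otimes\mathbb C$. If $X$ is projective, then $H^s(X,I\Omega^r)=\mathrm{gr}^r_FIH^{r+s}(X,\mathbb C)$.

Now let $X$ be symplectic, and let $\sigma_Y$ be the extension of $\sigma$ to $Y$. For $r\leq n$ put
$$\varphi_r=\pi\circ(\sigma_Y^{n-r}\wedge-)\circ\iota:\ I\Omega^r\longrightarrow I\Omega^{d-r}.$$
This is the map in Theorem C(1). It is an isomorphism over $X_{\rm reg}$, and $\varphi_n=1$.

For $x\in X$, let $(R,\mathfrak m)$ be the analytic local ring at $x$. It is a normal henselian domain. Let $A^r\in D^b(R)$ be the analytic stalk of $I\Omega^r$. Local duality, (H2) and (H1) give
$$H^j_{\mathfrak m}(A^r)\text{ is the Matlis dual of }H^{d-j}(A^{d-r}),\quad\text{so it vanishes for }r+j<d.\tag{2.1}$$

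**Proposition 2.1.** *The following hold at every $x\in X$.*

(a) *$\varphi_r$ is an isomorphism at $x$ for every $r<n$.*

(b) *If $A$ is a finite direct sum of complexes $A^r$, then $\mathrm{End}_{D(R)}(A)$ contains no nonzero $R$-torsion idempotent.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. By normality, the Poisson bracket on $X_{\rm reg}$ extends to $\mathcal O_X$.

**Case 1: there are regular functions $u,v$ vanishing at $x$ with $\{u,v\}(x)\ne0$.**

The vector fields $\{\,\cdot\,,v\}/\{u,v\}$ and $\{u,\cdot\,\}/\{u,v\}$ send $(u,v)$ to $(1,0)$ and $(0,1)$. Their flows, applied successively, give an isomorphism of analytic germs
$$(X,x)\cong(\mathbb C^2,0)\times(S,x),\qquad S=\{u=v=0\}.$$
So, near $x$, the variety $S$ is normal with rational singularities, and $S_{\rm reg}=S\cap X_{\rm reg}$. The form $\sigma|_{S_{\rm reg}}$ is nondegenerate because $\{u,v\}\neq0$. It extends to a resolution because $S$ has rational singularities [KS, Corollary 1.8]. Thus $S$ is symplectic of dimension $d-2$, and the proposition holds for $S$.

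Let $R'$ and $B^r$ be the local ring and the stalks for $S$. By (H4),
$$A^r\cong R\otimes_{R'}\big(B^r\oplus(B^{r-1})^{\oplus2}\oplus B^{r-2}\big).\tag{2.2}$$

For (b), write $A=R\otimes_{R'}B$, so that $\mathrm{End}(A)=R\otimes_{R'}\mathrm{End}(B)$. This module is free after localization at the prime $(u,v)$. A torsion idempotent $e$ therefore vanishes at that prime. Its reduction modulo $(u,v)$ is then a torsion idempotent of $\mathrm{End}(B)$, which is zero by induction. Hence $e$ lies in the Jacobson radical, and $e=0$.

For (a), induction gives $B^a\cong B^{d-2-a}$ for all $a$. By (2.2) there is some isomorphism $A^{d-r}\cong A^r$. Composing it with $\varphi_r$ gives $\psi\in\mathrm{End}(A^r)$.

At every prime of $R$ of height at most one, $A^r$ is a free module in degree zero and $\psi$ is invertible. Since $R$ is normal, the generic characteristic polynomial $c(t)$ of $\psi$ lies in $R[t]$, and $c(0)\in R^\times$. The element
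$$\tau=c(\psi)/c(0)=1-\psi\psi',\qquad \psi'\in R[\psi],$$
is torsion by Cayley–Hamilton. The finite commutative $R$-algebra $R[\psi]$ is a product of local rings. If $\tau$ were a unit in one factor, the identity of that factor would be a nonzero torsion idempotent, contrary to (b). Hence $1-\tau$ is a unit and $\psi$ is invertible.

**Case 2: all Poisson brackets vanish at $x$.**

The variety $X$ has a finite stratification by symplectic leaves [Ka, Theorem 2.3], so there are only finitely many such points. By Case 1, the proposition holds on a punctured neighbourhood of $x$. For $r<n$, the cone $C^r$ of $\varphi_r:A^r\to A^{d-r}$ therefore has cohomology of finite length. In particular $R\Gamma_{\mathfrak m}C^r=C^r$.

*Step 1: $H^j(A^r)=0$ for $r<j<d-r$.*

Here $r<n$. Since $j>r$, (H1) gives $H^j(A^{d-r})=0$. So $H^{j-1}(C^r)\to H^j(A^r)$ is surjective. This map factors through $H^j_{\mathfrak m}(A^r)$, which is zero by (2.1).

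*Step 2: $H^{d-r}(A^r)=0$ for $r\le n$.*

Let $\mathcal K$ be the stalk of $\mathcal K^{\rm an}_X$ at $x$. For $a<r$ we have $a<d-1-a$, so Step 1 gives
$$H^{d-1}(\mathrm{gr}_F^a\mathcal K)=H^{d-1-a}(A^a)=0.$$
Hence $H^{d-1}(\mathcal K/F^r\mathcal K)=0$, and $H^d(F^r\mathcal K)$ injects into $H^d(\mathcal K)$. The latter is $\mathcal H^0(IC_X)_x\otimes\mathbb C$, which vanishes by the support condition for $IC_X$. Since $\mathcal K$ lies in degrees $\le d$, the group $H^d(F^r\mathcal K)=0$ surjects onto $H^d(\mathrm{gr}^r_F\mathcal K)=H^{d-r}(A^r)$.

*Step 3: proof of (a).*

Let $r<n$. By Steps 1 and 2 and (H1), both $A^r$ and $A^{d-r}$ have cohomology only in degrees $\le r$. So does $C^r$. By the duality in (2.1), both have local cohomology only in degrees $\ge d-r$. Thus $C^r=R\Gamma_{\mathfrak m}C^r$ has cohomology only in degrees $\ge d-r-1$. Since $d-r-1>r$, we get $C^r=0$.

*Step 4: proof of (b).*

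A torsion idempotent $e$ extends to a neighbourhood of $x$, and vanishes away from $x$ by Case 1. So the summand $eA$ has cohomology of finite length. The injection $H^j(eA)\to H^j(A)$ therefore factors through $H^j_{\mathfrak m}(A)$.

But every map $H^j_{\mathfrak m}(A^r)\to H^j(A^r)$ is zero. By (H1) and (2.1), only $j=d-r$ needs checking. If $r\le n$, the target vanishes by Step 2. If $r\ge n$, the source vanishes by Step 2 and duality. Hence $eA=0$. ∎

### 2.2. Proof of Theorem C

Part (1) is Proposition 2.1(a). Part (2) follows from (1) and (H1).

For (3) we argue as Kaledin does for symplectic resolutions. Put $m=\lceil j/2\rceil$, and let $\mathcal K$ be the stalk of $\mathcal K_X^{\rm an}$ at $x$. By (2), $H^j(\mathrm{gr}^a_F\mathcal K)=H^{j-a}(A^a)=0$ for $a<m$. Hence $H^j(F^m\mathcal K)\to H^j(\mathcal K)$ is surjective.

The adjunction $IC_X\to i_{x*}i_x^*IC_X$ induces a morphism of filtered de Rham complexes. It follows that the mixed Hodge structure $V=\mathcal H^j(IC_X[-d])_x$ satisfies $F^mV_{\mathbb C}=V_{\mathbb C}$. Every Hodge type $(r,s)$ of $\mathrm{gr}^WV$ thus has $r\ge j/2$, and $s\geq j/2$ by conjugation. Since $IC_X$ is pure, $V$ has weights $\le j$. So $r=s=j/2$. ∎

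## 3. The LLV algebra

Let $X$ be a complex primitive symplectic variety. Put $H=H^2(X,\mathbb Q)$, $b=\dim H$, $M^i=IH^i(X,\mathbb Q)$ and $M=\bigoplus_i M^i$. We use these facts from [BL, §§3–6].

* **(S1)** For a resolution $Y$, the space $H$ is a sub-Hodge structure of $H^2(Y,\mathbb Q)$, and $H^{2,0}=H^{2,0}(Y)=\mathbb C\sigma$.
* **(S2)** $H$ carries a quadratic form $q(x)=(x,x)$ of signature $(3,b-3)$, compatible with the Hodge structure. It satisfies $(\sigma,\bar\sigma)>0$ and the Fujiki relation $\int x^{2n}=c\,q(x)^n$ with $c>0$.
* **(S3)** The base of the locally trivial Kuranishi family is smooth. Its period map to $\{[\sigma]:q(\sigma)=0,\ (\sigma,\bar\sigma)>0\}$ is a local isomorphism. The projective fibres are dense and are primitive symplectic varieties.

In a locally trivial family, the graded $H$-module $M$ is locally constant.

Let $L_x$ be multiplication by $x\in H$ on $M$. Let $\theta$ act on $M^i$ by $i-2n$. If $x$ satisfies hard Lefschetz, let $(L_x,\theta,\Lambda_x)$ be its $\mathfrak{sl}_2$-triple. The formula $F_x=\frac12q(x)\Lambda_x$ defines a rational map $H\dashrightarrow\mathrm{End}(M)$ over $\mathbb Q$.

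**Proof of Theorem B(1).** As in [Ti], we use two commuting $\mathfrak{sl}_2$-triples.

The maps $\iota,\pi$ of (H3) are $H$-linear on cohomology. So Theorem C(1) and (H5) show that
$$L_\sigma^k:IH^{n-k,s}\xrightarrow{\ \sim\ }IH^{n+k,s}.\tag{3.1}$$
We obtain a triple $(L_\sigma,\theta',\Lambda')$ and its conjugate $(L_{\bar\sigma},\theta'',\Lambda'')$, where $\theta'=r-n$ and $\theta''=s-n$ on $IH^{r,s}$.

An operator commuting with the first two members of a triple commutes with the third. Applying this twice shows that the two triples commute. For $x=\alpha\sigma+\beta\bar\sigma$ with $\alpha\beta\ne0$ we therefore have $\Lambda_x=\alpha^{-1}\Lambda'+\beta^{-1}\Lambda''$, and
$$F_x=(\sigma,\bar\sigma)(\beta\Lambda'+\alpha\Lambda'').\tag{3.2}$$
Thus $F_{x+y}=F_x+F_y$ and $[F_x,F_y]=0$ whenever $x,y$ form a basis of the real plane $\langle\mathrm{Re}\,\sigma,\mathrm{Im}\,\sigma\rangle$.

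Apply this to all projective fibres in (S3). The resulting pairs $(x,y)$ are dense in a nonempty open subset of $H_{\mathbb R}\times H_{\mathbb R}$, hence Zariski dense. Both identities therefore hold identically. An additive rational map is regular, and is linear in characteristic zero. So $L$ and $F$ are linear maps satisfying
$$[L_x,L_y]=[F_x,F_y]=0,\qquad [L_x,F_y]+[L_y,F_x]=(x,y)\theta,\tag{3.3}$$
together with $[\theta,L_x]=2L_x$ and $[\theta,F_x]=-2F_x$.

Put $D_{x,y}=[L_x,F_y]-\frac12(x,y)\theta$, which is skew in $x,y$. Put $(x\wedge y)z=(y,z)x-(x,z)y$. We claim that
$$[D_{x,y},L_z]=L_{(x\wedge y)z},\qquad[D_{x,y},F_z]=F_{(x\wedge y)z}.\tag{3.4}$$
In each equation, the difference of the two sides is skew in $x,y$. By (3.3) and the Jacobi identity, it is symmetric in $x,z$ for the first equation, and in $y,z$ for the second. A trilinear map with such symmetries is zero. This proves (3.4). The Jacobi identity now determines the brackets $[D_{x,y},D_{z,w}]$ as well.

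The same relations hold on $H\oplus\mathbb Qe\oplus\mathbb Qe'$, where $e,e'$ are isotropic and $(e,e')=-1$. Here $\theta$ acts on $e,H,e'$ by $-2,0,2$, and
$$L_x:\ e\mapsto x,\ \ y\mapsto(x,y)e',\ \ e'\mapsto0,\qquad F_x:\ e'\mapsto x,\ \ y\mapsto(x,y)e,\ \ e\mapsto0.$$
These operators identify $\mathfrak{so}(H\oplus U)$ with $H\oplus(\mathbb Q\theta\oplus\Lambda^2H)\oplus H$. We obtain a nonzero homomorphism $\mathfrak{so}(H\oplus U)\to\mathfrak{gl}(M)$. It is injective because the source is simple, as $b+2\geq5$. Its image is the LLV algebra, since a hard Lefschetz class has $q(x)\ne0$ by (S2).

Finally, $F_{\bar\sigma}=(\sigma,\bar\sigma)\Lambda'$ by (3.2). So the element
$$W=D_{\sigma,\bar\sigma}/(\sigma,\bar\sigma)\in\mathfrak{so}(H)_{\mathbb C}\tag{3.5}$$
acts on $IH^{r,s}$ by $\theta'-\theta/2=(r-s)/2$. It acts on $H^{2,0},H^{1,1},H^{0,2}$ by $1,0,-1$. ∎

By (3.4), $\mathrm{Spin}(H)$ acts on $M$, preserving degrees, with $gL_xg^{-1}=L_{gx}$.

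**Proof of Theorem B(2).** This deduction follows [SY, FSY]. Let $f:X\to B$ be the fibration, and let $\eta$ be the pullback of an ample class. Then $\eta\ne0$, and $q(\eta)=0$ by (S2). Some element of $\mathrm{Spin}(H)(\mathbb C)$ sends $\eta$ to $\sigma$. Hence $L_\eta$ and $L_\sigma$ have the same graded Jordan type.

By the decomposition theorem, $M$ is a direct sum of $L_\eta$-stable graded pieces $M_i$ with
$$M_i^{i+j}=H^{j-n}\big(B,{}^p\mathcal H^{i-n}(Rf_*IC_X)\big)\cong \mathrm{Gr}_i^PIH^{i+j}.$$
By hard Lefschetz on $B$, the piece $M_i$ is a sum of Jordan strings centred in degree $n+i$. By (3.1), $\bigoplus_jIH^{j,i}$ is a sum of Jordan strings for $L_\sigma$ centred in degree $n+i$. Comparing the two gives $\dim M_i^{i+j}=Ih^{j,i}=Ih^{i,j}$. ∎

## 4. Frobenius on intersection cohomology

In this section $K\subset\mathbb C$ is a number field. We give $\mathbb Q_\ell(-1)$ Hodge–Tate weight $1$, and "Frobenius" means geometric Frobenius. We use three standard facts.

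* The $p$-adic cohomology of a smooth projective variety over a $p$-adic field is de Rham, with Hodge–Tate multiplicities equal to the Hodge numbers. It is crystalline in the case of good reduction [Ts].
* In that case, crystalline and $\ell$-adic Frobenius ($\ell\neq p$) have the same characteristic polynomial, which lies in $\mathbb Z[t]$ [KM].
* The Newton polygon of a crystalline representation lies on or above its Hodge polygon, with the same endpoints. This is a consequence of weak admissibility.

Let $Z$ be a $K$-variety. Consider tuples consisting of a class in $K_0(D^b_c(Z,\mathbb Q_\ell))\otimes\mathbb Q$ for every $\ell$, and a class in $K_0(\mathrm{MHM}(Z_{\mathbb C}))\otimes\mathbb Q$. Call a tuple *geometric* if it is a $\mathbb Q$-linear combination of the tuples $[Rg_!\mathbb Q(m)]$, where $g:V\to Z$ is a morphism of varieties and $m\in\mathbb Z$. The point is that one expression works in all realizations.

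Geometric tuples are stable under pullback and under pushforward with compact support. By compactification and resolution, they are spanned by those with $V$ smooth and $g$ proper. Hence they are also stable under Verdier duality $\mathbb D$.

**Proposition 4.1.** *If $X$ is a symplectic variety over $K$, then the class of $I=IC_X[-d]$ is geometric.*

*Proof.* We combine Theorem C(3) with the duality argument from Gabber's proof of independence of $\ell$ [Fu].

Let $X_0\supset X_{\rm reg}$ be a maximal open set on which $[I]$ is geometric, and suppose $X_0\neq X$. Choose a nonempty smooth irreducible open subset $S$ of $X\setminus X_0$ on which the cohomology sheaves of $I$ are lisse. Put $c=d-\dim S>0$. It suffices to show that $[I|_S]$ is geometric after shrinking $S$. Indeed, $[I]$ is then geometric on the larger open set $X_0\cup S$.

*Step 1: a formula for the stalks.*

Put $\mathcal V=\bigoplus_j\mathcal H^j(I)|_S$. Only even $j$ occur, by Theorem C(3), so $[I|_S]=[\mathcal V]$. Let $u:X_0\to X_0\cup S$ be the inclusion. On $X_0\cup S$ we have $[I]=[u_!u^*I]+[\mathcal V]$ and $\mathbb DI=I(d)[2d]$. Dualizing and restricting to $S$ gives
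$$[\mathcal V]-[\mathcal V^\vee(-c)]=\big(\mathbb D[u_!u^*I]\big)(-d)\big|_S.$$
The right side is geometric. After shrinking $S$, it has the form $\sum_\alpha a_\alpha[R^{j_\alpha}g_{\alpha*}\mathbb Q(m_\alpha)]$, with $a_\alpha\in\mathbb Q$ and each $g_\alpha$ smooth and projective over $S$.

By purity of $IC_X$ [BBD, Sa2], $\mathcal H^j(I)$ has weights $\le j$. (In the $\ell$-adic case, weights are measured after spreading out over $\mathbb Z$.) By the support condition, only $j<c$ occurs on $S$. So $\mathcal V$ has weights $<c$, while $\mathcal V^\vee(-c)$ has weights $>c$. For $w<c$, the weight-$w$ part $\mathcal V_w$ of the semisimplification of $\mathcal V$ therefore satisfies
$$[\mathcal V_w]=\sum_{j_\alpha-2m_\alpha=w}a_\alpha[R^{j_\alpha}g_{\alpha*}\mathbb Q(m_\alpha)]\tag{4.1}$$
in every realization.

By Theorem C(3), the Hodge realization of $\mathcal V_w$ is zero for $w$ odd. Comparing ranks in (4.1), so are the other realizations. Fix an even $w$ and put $\mathcal A=\mathcal V_w(w/2)$. Its Hodge realization has type $(0,0)$.

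*Step 2: each $\mathcal A_\ell$ has finite monodromy.*

Spread the $g_\alpha$ out to smooth projective morphisms over a smooth connected $\mathbb Z[1/N]$-model $\mathcal S$ of $S$. By (4.1), every simple summand of $\mathcal A_\ell$ is a subquotient of some $R^{j_\alpha}g_{\alpha*}\mathbb Q_\ell(m_\alpha+w/2)$. So $\mathcal A_\ell$ is lisse on $\mathcal S[1/\ell]$.

Let $z\in\mathcal S$ be a closed point of residue characteristic $p$. By (4.1), the multiset $E_z$ of Frobenius eigenvalues on $\mathcal A_\ell$ is independent of $\ell\ne p$ and stable under $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)$. Its elements have absolute value $1$ at every place not above $p$.

Lift $z$ to a point of $\mathcal S$ over the Witt vectors of its residue field. The fibre of $\mathcal A_p$ at the generic point of this lift is crystalline, being a sum of subquotients of crystalline representations. By (4.1), its Hodge–Tate weights are all zero, and its crystalline Frobenius eigenvalues form the multiset $E_z$. These eigenvalues are therefore $p$-adic units. Since $E_z$ is Galois stable, this holds at every place above $p$.

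By Kronecker's theorem, $E_z$ consists of roots of unity. Their degrees are at most the rank of $\mathcal A$, so their orders are bounded. By Chebotarev's theorem, the identity component of the algebraic monodromy group of $\mathcal A_\ell$ is unipotent. It is also reductive, because $\mathcal A_\ell$ is semisimple. So it is trivial.

*Step 3: conclusion.*

By Chebotarev's theorem again, the character of $\mathcal A_\ell$ on $\pi_1(S)$ is $\mathbb Q$-valued and independent of $\ell$. By Artin's induction theorem, it is a $\mathbb Q$-linear combination of permutation characters. So there are finite étale covers $f_\beta$ of $S$ and $b_\beta\in\mathbb Q$ with $[\mathcal A_\ell]=\sum b_\beta[f_{\beta*}\mathbb Q_\ell]$ for all $\ell$.

By (4.1) and the étale–Betti comparison, the same identity holds for the Betti local systems. It then holds in the Hodge realization, because a variation of type $(0,0)$ is determined by its local system. Thus every $[\mathcal V_w]$ is geometric, and so is $[\mathcal V]$. ∎

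Over any field of characteristic zero, if $Y\to X$ is a projective resolution of a projective variety, then
$$IH^i(X_{\bar K},\mathbb Q_\ell)\text{ is a Galois subquotient of }H^i(Y_{\bar K},\mathbb Q_\ell).\tag{4.2}$$
This follows from the decomposition theorem, since the perverse filtration and the decomposition of its graded pieces by supports are canonical.

**Corollary 4.2.** *Let $X$ be a projective symplectic variety over a number field $K$, and put $M^i_\ell=IH^i(X_{\bar K},\mathbb Q_\ell)$.*

(a) *$M^i_\ell$ is de Rham at each place above $\ell$, and the Hodge–Tate weight $r$ has multiplicity $Ih^{r,i-r}$.*

(b) *At almost every place, Frobenius on $M^i_\ell$ has characteristic polynomial in $\mathbb Q[t]$. Its Newton polygon lies on or above the Hodge polygon of $IH^i$, with the same endpoints.*

*Proof.* Push the class in Proposition 4.1 forward to $\mathrm{Spec}\,K$ and take the part of weight $i$. This gives smooth projective $K$-varieties $Y_\alpha$ such that
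$$[IH^i(X)]=\sum a_\alpha[H^{i+2m_\alpha}(Y_\alpha)(m_\alpha)]$$
in all realizations. Together with (4.2), this proves (a).

Let $v\mid p$, with $p\neq\ell$, be a place of good reduction for $Y$ and all $Y_\alpha$. Then $M^i_p$ is crystalline at $v$ by (4.2). The identity shows that its crystalline Frobenius has the same characteristic polynomial as Frobenius on $M^i_\ell$, and that this polynomial is rational. Now (b) follows from (a) for the prime $p$ and weak admissibility. ∎

## 5. The defect is finite

Let $X$ be a primitive symplectic variety over a finitely generated field $K\subset\mathbb C$, and put $\Gamma_K=\mathrm{Gal}(\bar K/K)$. We use the notation of §3 for $X_{\mathbb C}$. Fix $\ell$, and let $\rho$ be the Galois representation on $H_\ell\oplus M_\ell$. We freely replace $K$ by finite extensions.

By (S1) and the Lefschetz $(1,1)$ theorem, we may assume that
$$H^2(Y_{\bar K},\mathbb Q_\ell)=H_\ell\oplus\mathbb Q_\ell(-1)^{\oplus m}\tag{5.1}$$
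for all $\ell$, the second summand being spanned by divisor classes. So over a number field, $H_\ell$ also satisfies Corollary 4.2, with Hodge numbers $(1,b-2,1)$ and with integral Frobenius polynomials.

### 5.1. The splitting

Let $h\in H$ be an ample class defined over $K$. Put
$$G=\mathbb G_m\times\mathrm{Spin}(h^\perp).$$
It acts on $H\oplus M$: an element $t\in\mathbb G_m$ acts by $t^2$ on $H$ and by $t^i$ on $M^i$, and the second factor acts as in §3. Write $\deg$ for the corresponding generator of $\mathrm{Lie}\,\mathbb G_m$.

The image of $G$ in $\mathrm{GL}(H)$ is $\bar G=\mathbb G_m\times\mathrm{SO}(h^\perp)$. The kernel of $G\to\bar G$ is generated by $-1\in\mathbb G_m$ and the element $\exp(2\pi\sqrt{-1}\,W)$ of the spin group. By (3.5), both act on $M^i$ by $(-1)^i$.

Define the **defect group** $P$ to be the algebraic group of graded linear automorphisms of $M$ that commute with every $L_x$. As in [FFZ, §6], $P$ commutes with $L_x$ and $\theta$, hence with $\Lambda_x$. It therefore commutes with the LLV algebra and with $G$.

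The Galois action on $H_\ell(1)$ fixes $h$ and preserves the polynomial $\int x^{2n}$. By (S2), it preserves $q$. So an open subgroup of $\Gamma_K$ acts on $H_\ell$ through $\bar G(\mathbb Q_\ell)$. The map $G(\mathbb Q_\ell)\to\bar G(\mathbb Q_\ell)$ is an isomorphism on small compact open subgroups. After enlarging $K$, the action on $H_\ell$ thus lifts to a continuous homomorphism $\kappa:\Gamma_K\to G(\mathbb Q_\ell)$.

Both $\rho(\gamma)$ and $\kappa(\gamma)$ conjugate $L_x$ to $L_{\gamma x}$. Therefore
$$\rho(\gamma)=\kappa(\gamma)\,\delta(\gamma),\qquad\delta(\gamma)\in P(\mathbb Q_\ell).$$
Since $P$ commutes with $G$, the map $\delta$ is a continuous homomorphism.

**Theorem 5.1.** *The image of $\delta$ is finite. Thus $\rho=\kappa$ on an open subgroup of $\Gamma_K$.*

We use a trace argument; compare the trace rigidity for Hodge cocharacters in [TZ]. Put
$$\mu_i=\sum_{r+s=i}Ih^{r,s}\,(r-i/2)^2.$$
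Over an algebraically closed field of characteristic zero, call $\xi\in\mathfrak{so}(H)$ *standard* if it is diagonalizable on $H$ with eigenvalues $1,0,\dots,0,-1$.

**Lemma 5.2.** *Let $\xi$ be standard, and let $\zeta\in\mathrm{Lie}\,P$ be diagonalizable with rational eigenvalues. Then $\mathrm{Tr}((\xi+\zeta)^2\mid M^i)\geq\mu_i$, with equality only if $\zeta=0$ on $M^i$.*

*Proof.* By Witt's theorem, all standard elements are conjugate under $\mathrm{SO}(H)$, since $b\geq3$. The element $W$ is standard, so $\mathrm{Tr}(\xi^2\mid M^i)=\mu_i$. The Lie algebra $\mathfrak{so}(H)$ is spanned by commutators and commutes with $\zeta$, so $\mathrm{Tr}(\xi\zeta\mid M^i)=0$. The trace in question is therefore $\mu_i+\mathrm{Tr}(\zeta^2\mid M^i)$. ∎

### 5.2. Proof of Theorem 5.1

In Steps 1–3, $K$ is a number field. Enlarge it so that the Zariski closure $\mathcal G$ of the image of $(\kappa,\delta)$ in $(G\times P)_{\mathbb Q_\ell}$ is connected.

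*Step 1: inertia above $\ell$ has finite image under $\delta$.*

Let $v\mid\ell$. The Sen operator of a continuous $\ell$-adic representation of $\Gamma_{K_v}$ is compatible with tensor operations. It lies in the $\mathbb C_\ell$-span of the Lie algebra of the image, and it vanishes exactly when inertia has finite image [Sen].

Let $(\Theta,\zeta)\in(\mathrm{Lie}\,G\oplus\mathrm{Lie}\,P)\otimes\mathbb C_\ell$ be the Sen operator of $(\kappa,\delta)$. The Hodge–Tate weights of $H_\ell$ show that $\Theta=\frac12\deg+\xi$ with $\xi$ standard.

By Corollary 4.2(a), $\xi+\zeta$ is diagonalizable on $M^i$, with eigenvalues $r-i/2$ of multiplicity $Ih^{r,i-r}$. Since $\xi$ and $\zeta$ commute, $\zeta$ is diagonalizable with rational eigenvalues. Equality holds in Lemma 5.2 for every $i$, so $\zeta=0$.

*Step 2: the image of $\delta$ is unipotent.*

We first find many places where $H_\ell$ is ordinary, by the usual argument for K3 surfaces (see [BZ]).

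The trace $\tau$ on $H_\ell(1)$ is a regular function on $\mathcal G$. It is not constant. Otherwise $H_\ell(1)$ would have trivial semisimplification, contrary to its Hodge–Tate weights. So
$$\Omega=\{g\in\mathcal G:\ \tau(g)\notin\mathbb Z\cap[-b,b]\}$$
is a dense open subset of $\mathcal G$. Consider Frobenius elements $\Phi$ with image in $\Omega$, at places of prime norm $p$, omitting finitely many bad places. By Chebotarev's theorem, their images are Zariski dense in $\mathcal G$.

Fix such a $\Phi$, and let $\nu$ be any valuation of $\bar{\mathbb Q}\subset\bar{\mathbb Q}_\ell$ with $\nu(p)=1$. We have $|\tau(\Phi)|\le b$, so the integer $\mathrm{Tr}(\Phi\mid H_\ell)=p\,\tau(\Phi)$ is prime to $p$. The smallest slope of $\Phi$ on $H_\ell$ is therefore $0$. The next is at least $1$, because the Newton polygon lies above the Hodge polygon. The form $q$ makes the slopes symmetric about $1$. So the slopes are $0,1,\dots,1,2$.

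The eigenvalues of $\Phi$ on $H_\ell(1)$ have absolute value $1$ at every place not above $p$. The same holds for the spin component of $\kappa(\Phi)$ in any representation, since the square of each eigenvalue is a monomial in the former eigenvalues. The $\mathbb G_m$-component of $\kappa(\Phi)$ is a square root of $p$. By (4.2), the eigenvalues of $\rho(\Phi)$ on $M^i_\ell$ are Weil numbers of weight $i$. Hence the eigenvalues of $\delta(\Phi)$ are algebraic, with absolute value $1$ at every place not above $p$.

Let $g$ be an element of a linear algebraic group with algebraic eigenvalues. Write $\nu(g)$ for the operator acting by $\nu(\lambda)$ on each generalized $\lambda$-eigenspace. It lies in the Lie algebra, since it is a rational cocharacter of the diagonalizable group generated by the semisimple part of $g$.

The slopes on $H_\ell$ show that $\nu(\kappa(\Phi))=\frac12\deg+\xi$ with $\xi$ standard. Put $\zeta=\nu(\delta(\Phi))$. If $s_1,s_2,\dots$ are the slopes of $\rho(\Phi)$ on $M^i_\ell$, then
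$$\mathrm{Tr}((\xi+\zeta)^2\mid M^i)=\sum_k(s_k-i/2)^2\le\mu_i.$$
The inequality holds by convexity, since Corollary 4.2(b) says that the Hodge slopes majorize the Newton slopes. Lemma 5.2 gives $\zeta=0$.

This holds for every $\nu$. By Kronecker's theorem, the eigenvalues of $\delta(\Phi)$ are roots of unity. Only finitely many roots of unity have degree at most $\dim M$ over $\mathbb Q_\ell$. So the characteristic polynomial of the $P$-component takes finitely many values on a dense subset of the connected group $\mathcal G$. It is therefore constant, and the image of $\mathcal G$ in $P$ is unipotent.

*Step 3: $\delta$ is trivial.*

This step is the argument of [IZ, §2.1]. A nontrivial unipotent group has $\mathbb G_a$ as a quotient. So if $\delta\neq1$, we obtain a nonzero continuous homomorphism $\Gamma_K\to\mathbb Q_\ell$ that factors through $\delta$. It is unramified above $\ell$ by Step 1, and at all other finite places by local class field theory. This contradicts the finiteness of the class group.

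*Step 4: finitely generated fields.*

The Lie algebra $\mathfrak a=\mathbb Q_\ell\deg\oplus\,\mathfrak{so}(H_\ell)$, acting on $H_\ell\oplus M_\ell$, acts faithfully on $H_\ell$. So the theorem is equivalent to the inclusion $\mathrm{Lie}\,\rho(\Gamma_K)\subset\mathfrak a$.

Moreover, $\mathfrak a$ depends only on the graded $H_\ell$-module $M_\ell$. Indeed, $\mathfrak{so}(H_\ell)$ is the derived algebra of the degree-zero part of the LLV algebra, and it acts on $H_\ell$ through commutators with the $L_x$.

Spread $X$ out over a smooth $\mathbb Q$-variety with function field $K$. After shrinking the base, all fibres are primitive symplectic. By generic base change, we may also assume that their $H^2$ and $IH^*$ form lisse sheaves, compatibly with the module structure. By Serre's form of Hilbert irreducibility [Se, §10.6], some closed point has the same Galois image on $H_\ell\oplus M_\ell$ as the generic point. The number field case, applied to that fibre, gives the required inclusion. ∎

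## 6. Proof of Theorem A

### 6.1. Degree two

We use Moonen's theorem [Mo]. It says that the Mumford–Tate conjecture holds for $H^2$ of a smooth projective variety with $h^{2,0}=1$, provided the variety is a fibre of a smooth projective family, over a smooth connected base, whose variation of Hodge structure on $H^2$ is not isotrivial.

**Lemma 6.1.** *In the setting of §5, the Mumford–Tate conjecture holds for $H$.*

*Proof.* Suppose $b=3$. Then $\bar G$ is a two-dimensional torus containing both groups to be compared. The complex Lie algebra of $\mathrm{MT}(H)$ contains $\deg$ and $W$, so $\mathrm{MT}(H)=\bar G$.

For the Galois group, specialize to a number field as in Step 4. The Lie algebra of the Zariski closure contains $\deg$, which is the operator recording the weights of a Frobenius element. After extending scalars, it also contains the Sen operator $\frac12\deg+\xi$, with $\xi\neq0$. So this group also has dimension two.

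Suppose $b\ge4$. By (5.1), it suffices to prove the conjecture for $H^2$ of any smooth projective variety birational to $X_{\mathbb C}$. Let $X'\to X_{\mathbb C}$ be a projective $\mathbb Q$-factorial terminalization [BCHM]. It is primitive symplectic with $b_2(X')\ge4$. All its small flat deformations are locally trivial [Na].

Let $\mathcal L$ be a very ample line bundle on $X'$ without higher cohomology. By (S3), the deformations of $(X',\mathcal L)$ form a family of dimension $b_2(X')-3\geq1$ with immersive period map. Each small deformation of the pair embeds in the same projective space. So the period map is nonconstant on the germ of the Hilbert scheme at $[X']$.

We can therefore choose a smooth algebraic curve $C$, a point $c\in C$, and a flat projective family $\mathcal X\to C$ with $\mathcal X_c=X'$ and nonconstant periods near $c$. This family is locally trivial near $c$, so a generator of $T_C$ lifts locally to a vector field on $\mathcal X$. Vector fields lift to the functorial resolution $\mathcal Y\to\mathcal X$ [Ko].

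After shrinking $C$ around $c$, the morphism $\mathcal Y\to C$ is thus smooth and projective, and resolves the fibres of $\mathcal X$. By (S1), its fibres have $h^{2,0}=1$ and nonconstant periods. Moonen's theorem applies to $\mathcal Y_c$. ∎

### 6.2. Primitive varieties

*Parts (2) and (3).* Let $G'$ be the image of $G$ in $\mathrm{GL}(H\oplus M)$. It contains $\mathrm{MT}(H\oplus M)$, because its complex Lie algebra contains $\deg$ and $W$. By Theorem 5.1, $G'_{\mathbb Q_\ell}$ also contains the identity component of the Zariski closure of the Galois image.

By Lemma 6.1, these two connected subgroups of $G'_{\mathbb Q_\ell}$ have the same image in $\bar G_{\mathbb Q_\ell}$. The map $G'\to\bar G$ has finite kernel, so they are equal. Projecting to $\mathrm{GL}(M^i)$ proves (3). Mumford–Tate groups of polarizable Hodge structures are reductive, so (2) follows.

*Part (1).* We use the tensor-square argument of [IZ]. Let $K$ be a finite extension of $\mathbb Q_p$. For $\ell=p$, the representation $M^i_\ell$ is potentially semistable by (4.2), so its Weil–Deligne representation is defined. Purity is insensitive to finite extensions of $K$, and is stable under tensor products, duals and direct summands.

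Weight–monodromy is known for smooth projective varieties in degrees at most two. The Lefschetz theorems reduce this to surfaces, where it follows from [RZ, dJ] for $\ell\neq p$ and from [Mk, Nk, Ts, dJ] for $\ell=p$. By (5.1), $H_\ell$ is pure of weight $2$.

The variety $X$ descends to a finitely generated subfield of $K$. By Theorem 5.1, after a finite extension $\Gamma_K$ acts on $H_\ell\oplus M_\ell$ through $G(\mathbb Q_\ell)$.

The kernel of $G\to\bar G$ acts on $M^i$ by scalars $\pm1$. So $M^i\otimes M^i$ is a representation of the reductive group $\bar G\subset\mathrm{GL}(H)$, on which a scalar $\lambda$ acts by $\lambda^i$. It is therefore a direct summand of a sum of representations $H^{\otimes a}\otimes(H^\vee)^{\otimes a'}$ with $a-a'=i$. Hence $M^i_\ell\otimes M^i_\ell$ is pure of weight $2i$.

Let $\alpha$ be a Frobenius eigenvalue on the $j$-th monodromy-graded piece of $M^i_\ell$. Then $\alpha^2$ occurs on the $2j$-th piece of the tensor square, so it has weight $2i+2j$. Thus $\alpha$ has weight $i+j$, which proves (1).

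### 6.3. Arbitrary projective symplectic varieties

We use the singular Beauville–Bogomolov decomposition, due to Druel, Greb–Guenancia–Kebekus and Höring–Peternell [HP]. After a finite extension of $K$, it gives a finite cover of $X$, étale in codimension one, that is a product of an abelian variety, irreducible symplectic varieties, and Calabi–Yau varieties of dimension at least three.

Factors of the last kind have no reflexive 1-forms or 2-forms. They cannot occur, since the pullback of $\sigma$ is generically nondegenerate. So the cover is $A\times\prod_kX_k$, with $A$ abelian and each $X_k$ primitive symplectic.

As a graded Galois representation, $IH^*(X)$ is a direct summand of
$$IH^*\Big(A\times\prod_kX_k\Big)=H^*(A)\otimes\bigotimes_kIH^*(X_k).$$
Statements (1) and (2) hold for each $X_k$ by §6.2. They hold for $H^*(A)=\Lambda^*H^1(A)$, by weight–monodromy in degree one and by Faltings's semisimplicity theorem [FW]. Purity and semisimplicity pass to tensor products and direct summands. This completes the proof of Theorem A. ∎
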